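\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\inv}{^{-1}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{VolThm}{Theorem \ref{th:volume}}
\newtheorem*{ExpThm}{Theorem \ref{th:expansion}}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

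\begin{document}

\title[Twisting and volume]{Relative twisting and the volume of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\ell^2$--torsion of a free-by-cyclic group plays the role of the volume of a fibered hyperbolic 3--manifold. We prove that, for a fully irreducible outer automorphism, this volume is at least a universal constant times the translation length in Outer space divided by the relative twisting. Volume and translation length are therefore comparable whenever an axis avoids the thin part, which answers a question of Clay. We also prove that the $\ell^2$--Alexander torsion of any exponentially growing outer automorphism determines its expansion factor. Both results come from an estimate for the singular values of Fox derivatives.
\end{abstract}
\maketitle

\section{Introduction}\label{sc:intro}

A pseudo-Anosov mapping class has two basic measures of size: its translation length in Teichm\"uller space, and the hyperbolic volume of its mapping torus. Brock showed that the volume is comparable to the Weil--Petersson translation length \cite{Brock}, and Kojima and McShane gave an explicit upper bound for it in terms of the Teichm\"uller translation length \cite{KM}. Large twisting about a curve increases the Teichm\"uller translation length while the volume stays bounded, so there is no reverse inequality in general. Kin, Kojima and Takasawa proved one with a constant that depends on the surface and on the systole of the mapping torus \cite{KKT}.

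Both quantities have counterparts for $\phi\in\Out F_k$. A fully irreducible $\phi$ has translation length $\log\lambda_\phi$ in Outer space $CV_k$, where $\lambda_\phi$ is its expansion factor. The mapping torus $G_\phi=F_k\rtimes_\phi\BZ$ carries no preferred metric, but it has an $\ell^2$--torsion $\rho^{(2)}(G_\phi)$. We write
\[ \Vol(\phi)=-\rho^{(2)}(G_\phi). \]
If $\phi$ is induced by a pseudo-Anosov homeomorphism, then $6\pi\Vol(\phi)$ is the hyperbolic volume of the mapping torus, by L\"uck and Schick \cite{LS}.

Clay proved that $\Vol(\phi)\le 3(k-1)\log\lambda_\phi$ for irreducible $\phi$ \cite{Clay}. He asked for a lower bound like that of Kin, Kojima and Takasawa, and conjectured that $\Vol(\phi)>0$ whenever $\phi$ grows exponentially. He later proved positivity under a \emph{chain flare condition} \cite{Clay2}, but this condition can fail on the rose even for atoroidal irreducible automorphisms \cite{RA}. The lower bounds for surfaces rest on hyperbolic 3--manifold geometry, which is not available for $G_\phi$.

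We give such a lower bound in terms of the \emph{relative twisting} of Clay and Pettet \cite{CP}. Their number $\tau_a(T,\Lambda)$ measures how many times a leaf of a lamination $\Lambda$ runs along the axis of $a\in F_k$ in a tree $T$. For a fully irreducible $\phi$ with stable tree $T_+$ and stable lamination $\Lambda_+$, we set
\[ \tw(\phi)=\sup_{1\ne a\in F_k}\tau_a(T_+,\Lambda_+). \]
This number is finite and at least $1$.

\medskip\noindent{\bf Volume:} Our main result says that, in a given rank, twisting is the only reason for volume and translation length to differ by a large factor.

\begin{VolThm}
There is a universal constant $c>0$ such that, for every $k\ge 2$ and every fully irreducible $\phi\in\Out F_k$,
\[ \frac{c}{\tw(\phi)}\log\lambda_\phi\;\le\;\Vol(\phi)\;\le\;\frac{k}{2}\log\lambda_\phi . \]
\end{VolThm}

The constant $c$ does not depend on the rank. Let $CV_k^\epsilon$ be the set of graphs of volume one that have a cycle shorter than $\epsilon$. We obtain the bound that Clay asked for, with the systole measured along an axis in Outer space.

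\begin{corollary}\label{co:thick}
If some axis of a fully irreducible $\phi\in\Out F_k$ is disjoint from $CV_k^\epsilon$, then
\[ \frac{c\,\epsilon}{3}\log\lambda_\phi\;\le\;\Vol(\phi)\;\le\;\frac k2\log\lambda_\phi . \]
\end{corollary}

\begin{proof}
Proposition \ref{prop:thick} gives $\tw(\phi)\le 3/\epsilon$. Now apply Theorem \ref{th:volume}.
\end{proof}

\noindent{\bf Expansion:} The volume is one value of a function. A topological representative $f$ of $\phi$ determines an operator $J_f$ on $\ell^2$--chains, and $\Vol(\phi)$ is the value at $s=1$ of
\[ V_f(s)=\log\det(I-sJ_f), \]
where $\det$ is the Fuglede--Kadison determinant. For $0<s\le 1$ this is, up to normalization, the logarithm of the $\ell^2$--Alexander torsion of the fibration. For fibered 3--manifolds, Dubois, Friedl and L\"uck showed that it vanishes when $s<1/\lambda_\phi$ \cite{DFL}. We find the exact threshold, with no assumption of irreducibility.

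\begin{ExpThm}
Let $f$ be a relative train-track map for an exponentially growing $\phi\in\Out F_k$. Then $V_f(s)=0$ for $0<s\le\lambda_\phi^{-1/2}$, and $V_f(s)>0$ for $s>\lambda_\phi^{-1/2}$.
\end{ExpThm}

Thus the torsion function determines $\lambda_\phi$. The value $s=1$ gives the positivity conjectured by Clay.

The lower bound in Theorem \ref{th:volume} must depend on the twisting. We show in Section \ref{sc:example} that the products of Dehn twists $\delta_1^n\delta_2^{-n}$ studied in \cite{CP} have bounded volume, although their translation lengths tend to infinity. We do not claim that the factor $1/\tw(\phi)$ is optimal, and we do not obtain a full analogue of Brock's theorem.

Both theorems follow from a statement about a single word (Theorem \ref{th:fox}). If a reduced word of length $L$ contains no $\tau$-th power, then a portion of order $1/\tau$ of the singular values of one of its Fox derivatives is nearly as large as $\sqrt L$. The point is that this portion does not shrink as $L$ grows. We work on a fixed subspace of small dimension, and show that for \emph{every} vector in it the sums along distant parts of the word are almost orthogonal. The sum along the whole word then grows almost as a sum of orthogonal terms would.

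Three ideas in the argument are borrowed. The subspace is a free compression, as in free probability. The decay estimate for its projection follows Combes and Thomas \cite{CT}. The division of pairs of points according to the position of a base point goes back to Powers and Haagerup \cite{Powers,Haagerup}.

Section \ref{sc:prelim} collects background on train-tracks, twisting and $\ell^2$--torsion. In Section \ref{sc:twist} we bound the powers that occur in iterated images of edges. Section \ref{sc:fox} contains the estimate for Fox derivatives and is independent of Section \ref{sc:twist}. The two are combined in Section \ref{sc:volume} to prove the main theorems. Section \ref{sc:example} treats products of Dehn twists.

\section{Preliminaries}\label{sc:prelim}

\subsection{Train-tracks and axes}\label{ssc:tt}

A \emph{topological representative} of $\phi\in\Out F_k$ is a homotopy equivalence $f\co\Gamma\to\Gamma$ of a marked graph that induces $\phi$ and sends vertices to vertices and edges to edge paths. We write $[\alpha]$ for the tightening of a path $\alpha$.

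Every $\phi$ is represented by a \emph{relative train-track map} \cite[Theorem 5.12]{BH}. Such a map preserves a filtration $\emptyset=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_R=\Gamma$, and the transition matrix of each stratum $H_r=\overline{\Gamma_r-\Gamma_{r-1}}$ is zero or irreducible. The stratum is \emph{exponentially growing} if this matrix has Perron--Frobenius eigenvalue $\lambda_r>1$. In that case, for each edge $e$ of $H_r$, no edge of $H_r$ is cancelled when $f^n(e)$ is tightened \cite[Lemma 5.8]{BH}. The \emph{expansion factor} $\lambda_\phi$ is the largest $\lambda_r$, and $\phi$ is \emph{exponentially growing} if there is such a stratum.

Now let $\phi$ be fully irreducible. It has a \emph{train-track map} $f$, that is, a relative train-track map with a single stratum \cite{BH}. Give $\Gamma$ the metric in which $f$ stretches each edge by $\lambda_\phi$. The stable tree is $T_+=\lim\lambda_\phi^{-n}\widetilde\Gamma\phi^n$, and there is an equivariant map $\widetilde\Gamma\to T_+$ that is isometric on legal paths. The leaves of the stable lamination $\Lambda_+$ are legal, and each path $f^n(e)$ is a segment of a leaf \cite{BFH}.

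Factor $f$ as a continuous folding path and concatenate the translates of this path under powers of $\phi$. The result is a line of marked metric graphs $\Gamma_t$, $t\in\BR$, whose volumes take every positive value. Its image in $CV_k$ is what we call an \emph{axis} of $\phi$; compare \cite[Section 2.4]{CP}. The folding maps induce equivariant $1$--Lipschitz maps $f_t\co\widetilde\Gamma_t\to T_+$. These are isometric on leaves of $\Lambda_+$, since this holds at the translates of $\Gamma$ and every $\Gamma_t$ is preceded by such a translate.

\subsection{Bounded backtracking}

For a map $h\co T\to T'$ of trees, $BBT(h)$ is the least $B$ such that $h([x,y])$ lies in the $B$--neighborhood of $[h(x),h(y)]$ for all $x,y$. It is finite for lifts of topological representatives, and the maps $f_t$ above satisfy $BBT(f_t)\le\vol(\Gamma_t)$; see \cite{BFH} or \cite[Section 2.2]{CP}. It follows from the definition that
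\begin{equation}\label{eq:bbt}
BBT(h\circ h')\le BBT(h)+\Lip(h)\,BBT(h').
\end{equation}

\subsection{Relative twisting}

Let a group act on a tree $T$. We write $\ell_T(a)$ for the translation length of $a$, and $T^{\la a\ra}$ for its axis if $\ell_T(a)>0$. The following notions come from \cite[Definitions 2.5 and 4.1]{CP}.

\begin{definition}
For an integer $n\ge 1$, a segment \emph{$n$--covers} a hyperbolic element $a$ if it contains $x$ and $a^nx$ for some $x\in T^{\la a\ra}$. For a fully irreducible $\phi$ and $a$ with $\ell_{T_+}(a)>0$, the \emph{twist} $\tau_a(T_+,\Lambda_+)$ is the supremum, over the leaves of $\Lambda_+$, of the length of the intersection of the leaf with $T_+^{\la a\ra}$, divided by $\ell_{T_+}(a)$. The twist is $0$ if $a$ is elliptic.
\end{definition}

In a simplicial tree, whether a segment $n$--covers $a$ does not depend on the edge lengths.

\subsection{Singular values and $\ell^2$--torsion}\label{ssc:torsion}

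We refer to \cite{Luck} for von Neumann traces and dimensions. For a countable group $G$, let $\Tr$ be the trace on $G$--equivariant operators on sums of copies of $\ell^2(G)$, normalized so that $\ell^2(G)$ has dimension one. For a bounded equivariant operator $Y$ on $\ell^2(G)^n$ and $b>0$, put
\[ n_Y(b)=\Tr\one_{[b,\infty)}(|Y|). \]
This is the largest dimension of a closed invariant subspace on which $\|Y\xi\|\ge b\|\xi\|$. Hence $n_Y\ge n_Z$ for every matrix entry $Z$ of $Y$. The function $n_Y$ is unchanged if we replace $Y$ by its adjoint, multiply it by equivariant unitaries, or induce it to a larger group.

Let $f\co\Gamma\to\Gamma$ represent $\phi$, and let $E$ be the set of edges of $\Gamma$. In the universal cover of the mapping torus of $f$, the preimage of $\Gamma$ is a union of copies of $\widetilde\Gamma$, one at each integer height. The map $f$ lifts to a $G_\phi$--equivariant map of this union that raises height by one. Let $J_f$ be the induced operator on the space $\ell^2(G_\phi)^E$ of $\ell^2$--summable $1$--chains. Then
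\begin{equation}\label{eq:voldet}
\Vol(\phi)=\log\det(I-J_f);
\end{equation}
see \cite[Theorem 7.29]{Luck} and \cite[Section 4]{Clay}.

The \emph{Brown measure} $\mu_f$ of $J_f$ is the compactly supported measure on $\BC$, of total mass $|E|$, such that $\log\det(zI-J_f)=\int\log|z-z'|\,d\mu_f(z')$ for all $z\in\BC$ \cite{Brown}. For $|\zeta|=1$, multiplying the chains at height $n$ by $\zeta^n$ conjugates $J_f$ to $\zeta J_f$ and preserves traces. So $\mu_f$ is invariant under rotation, and Jensen's formula gives
\begin{equation}\label{eq:jensen}
V_f(s)=\int\log^+(s|z|)\,d\mu_f(z).
\end{equation}

We will use the following theorem. It is stated in \cite{HS} for $\mathrm{II}_1$ factors, and it applies here because our algebra embeds in such a factor preserving the normalized trace.

\begin{theorem}[Haagerup--Schultz \cite{HS}]\label{th:HS}
As $n\to\infty$, the spectral measures of $|J_f^n|^{1/n}$ converge weakly to the image of $\mu_f$ under $z\mapsto|z|$.
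\end{theorem}

\section{Bounding the twist}\label{sc:twist}

Clay and Pettet showed that large twisting of the unstable tree and lamination forces an axis into the thin part \cite[Theorem 5.3]{CP}. We need a version of this for the stable pair, and another for a single stratum. As in their proof, the tool is bounded backtracking.

\begin{lemma}\label{lm:overlap}
Let $h\co T\to T'$ be an equivariant map of trees with $BBT(h)\le B$ that is isometric on a segment $\sigma$. Suppose that $\ell_{T'}(a)=d>0$, and that $h(\sigma)$ meets the axis of $a$ in a segment longer than $d+2B$. Then $0<\ell_T(a)\le d$.
\end{lemma}

\begin{proof}
The axis of $a$ contains a segment $[y_1,y_2]\subset h(\sigma)\cap h(a\sigma)$ longer than $2B$. Let $p_i\in\sigma$ and $q_i\in a\sigma$ be preimages of $y_i$. The image of $[p_i,q_i]$ lies within $B$ of $y_i$, so $[p_1,q_1]$ and $[p_2,q_2]$ are disjoint. The bridge between them lies in both $[p_1,p_2]$ and $[q_1,q_2]$.

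Let $z$ be a point of the bridge. Then $z$ and $a\inv z$ belong to $\sigma$, and $h(z)$ is on the axis of $a$. As $h$ is isometric on $\sigma$, the distance from $z$ to $a\inv z$ is $d$. Finally, $a$ fixes no point of $T$, because it fixes none of $T'$.
\end{proof}

\begin{proposition}\label{prop:thick}
If an axis of a fully irreducible $\phi$ is disjoint from $CV_k^\epsilon$, then $\tw(\phi)\le 1+2/\epsilon\le 3/\epsilon$.
\end{proposition}

\begin{proof}
Suppose that $\tau_a(T_+,\Lambda_+)>\tau>1$, and put $d=\ell_{T_+}(a)$. Choose $t$ with $\vol(\Gamma_t)=(\tau-1)d/2$. Lemma \ref{lm:overlap}, applied to $f_t$ and a segment of a leaf, gives $\ell_{\widetilde\Gamma_t}(a)\le d$. After rescaling $\Gamma_t$ to have volume one, we obtain $\epsilon\le 2/(\tau-1)$. The second inequality holds because $\epsilon\le 1$.
\end{proof}

An axis is periodic, so it misses some $CV_k^\epsilon$. Hence $\tw(\phi)$ is finite. Also $\tw(\phi)\ge1$, since a long leaf segment crosses some oriented edge twice and so $1$--covers an element whose axis is legal.

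Now let $f$ be any relative train-track map, and let $e$ be an edge of an exponentially growing stratum $H_r$. Choose $p\ge 1$ such that $f^p(e)$ crosses $e$. Then $f^p$ preserves the component $\Gamma'$ of $\Gamma_r$ that contains $e$. It induces an automorphism of the free factor $A=\pi_1(\Gamma')$, because the image of $A$ is a free factor of $A$ of the same rank.

Let $T$ be the tree obtained from $\widetilde{\Gamma'}$ by collapsing all edges that lie over $\Gamma_{r-1}$. The group $A$ acts on $T$ without inversions and with trivial edge stabilizers. A lift of $f^p$ induces a map $h\co T\to T$. Fix a lift $\tilde e$ of $e$, and call the paths $w_n=h^n(\tilde e)$ \emph{tiles}. They are geodesics, because no edges of $H_r$ cancel. In the metric given by the Perron--Frobenius eigenvector, $h$ stretches every tile by $\lambda_r^p$. So the number of edges of $w_n$ is comparable to $\lambda_r^{pn}$.

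\begin{proposition}\label{prop:tiles}
There is an integer $\tau$ such that no tile $\tau$--covers any element of $A$. If $\phi$ is fully irreducible and $f$ is a train-track map, we can take $\tau\le 2\tw(\phi)$.
\end{proposition}

\begin{proof}
Put $\beta=\lambda_r^p$, and let $\epsilon_0$ be the least length of an edge of $T$. The map $h$ has bounded backtracking since $f^p$ does. By \eqref{eq:bbt} there is $B>0$ such that $BBT(h^j)\le B\beta^j$ for all $j\ge0$.

Suppose that $w_n$ $\tau$--covers $a$, where $\tau>1+2B/\epsilon_0$, and put $d=\ell_T(a)\ge\epsilon_0$. Let $j$ be the largest integer in $[0,n]$ with $2B\beta^j<(\tau-1)d$. Rescale the domain of $h^j$ by $\beta^j$, and twist its action so that $h^j$ is equivariant. Lemma \ref{lm:overlap}, with $\sigma=w_{n-j}$, gives $\epsilon_0\beta^j\le d$.

If $j<n$, then $2B\beta^{j+1}\ge(\tau-1)d\ge(\tau-1)\epsilon_0\beta^j$, so $\tau\le 1+2B\beta/\epsilon_0$. If $j=n$, then $\tau d\le\beta^n|\tilde e|\le d|\tilde e|/\epsilon_0$, where $|\tilde e|$ is the length of $\tilde e$. In both cases $\tau$ is bounded independently of $n$ and $a$. This proves the first statement.

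In the fully irreducible case $T=\widetilde\Gamma$, and tiles are leaf segments. Take $\tau=\lfloor\tw(\phi)\rfloor+1$, so that $2\le\tau\le2\tw(\phi)$. If a tile $\tau$--covers $a$, then it crosses a translate of every turn of the axis of $a$, and this axis is legal. The axis and the tile then both embed isometrically in $T_+$. This gives $\tau_a(T_+,\Lambda_+)\ge\tau>\tw(\phi)$, a contradiction.
\end{proof}

\section{Fox derivatives}\label{sc:fox}

Throughout this section, a countable group $A$ acts on a simplicial tree $T$ without inversions and with trivial edge stabilizers. All edges have length one. Fix an oriented edge $e$ and a geodesic edge path $w=e_1\cdots e_L$. Let $\mathcal I$ be the set of those $i$ for which $e_i=(a_ie)^{\varepsilon_i}$ with $a_i\in A$ and $\varepsilon_i=\pm1$. Put $N=|\mathcal I|$, and assume that $N\ge1$. The \emph{Fox derivative} of $w$ is
\[ \partial_ew=\sum_{i\in\mathcal I}\varepsilon_ia_i\in\BZ A, \]
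which acts on $\ell^2(A)$ by right multiplication. The mean square of its singular values is $N$. We show that a definite portion of them are nearly as large as $\sqrt N$.

\begin{theorem}\label{th:fox}
For every $\delta\in(0,1)$ there is an integer $M=M(\delta)$, depending only on $\delta$, with the following property. If $\tau\ge1$ is an integer and $w$ does not $\tau$--cover any element of $A$, then
\[ n_{\partial_ew}\Bigl(\tfrac12\sqrt{NL^{-\delta}}\Bigr)\ge\frac1{M\tau}. \]
\end{theorem}

We assume from now on that $w$ does not $\tau$--cover any element. Put $m=M\tau$, where $M$ will be chosen at the end of the section.

\subsection{Sheets and strands}

Let $C$ be a cyclic group of order $m$, and let $\hat A=A*C$. The space $\hat A\times_AT$ is a disjoint union of copies of $T$ indexed by $\hat A/A$, which we call \emph{sheets}. Let $o$ be the midpoint of $e$. Identify the points $[g,o]$ and $[gc,o]$ for all $g\in\hat A$ and $c\in C$, and call the resulting points \emph{marked}. Since $o$ has trivial stabilizer in $A$, the marked points correspond to the cosets in $\hat A/C$. The incidence graph of sheets and marked points is the Bass--Serre tree of $A*C$. So the glued space is a tree, in which distinct sheets share at most one point.

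For each $g\in\hat A$, attach two new rays to this tree, one at each end of the path $gw$. Call the resulting metric tree $X$. The path $gw$ and its two rays form a line, which we call a \emph{strand}. Parametrize it by an isometric embedding $\iota_g\co\BR\to X$ such that $\iota_g(i)$ is the midpoint of $ge_i$ for $1\le i\le L$. For $i\in\mathcal I$, the point $\iota_g(i)$ is the marked point $ga_iC$.

The next lemma is the only place where the hypothesis on $w$ is used.

\begin{lemma}\label{lm:shift}
Suppose that $g\ne g'$, and that $\iota_g(s)=\iota_{g'}(s+p)$ for all $s$ in a closed interval $K$ of positive length. Then $|p|>|K|/\tau$.
\end{lemma}

\begin{proof}
Each added ray belongs to just one strand, so the common segment lies in $gw\cap g'w$. It has positive length, so these two paths lie in the same sheet and $a=(g')\inv g$ belongs to $A$. This element carries the subsegment $\iota_1(K)$ of $w$ to $\iota_1(K+p)$, preserving the direction of $w$.

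If $p=0$, then $a\ne1$ fixes an edge, which is impossible. If $0<|p|\le|K|/\tau$, then $a$ is hyperbolic with translation length $|p|$, and its axis contains $\iota_1(K)$. Then $w$ $\tau$--covers $a$, contrary to hypothesis.
\end{proof}

\subsection{A subspace of small dimension}

Let $\mathcal H=\ell^2(\hat A\times\BZ)$. We think of the pair $(g,i)$ as located at the point $\iota_g(i)$ of $X$. Let $S$ be the unitary shift given by $(Sh)(g,i)=h(g,i-1)$. For $v\in\ell^2(\hat A/C)$, define $\alpha_v\in\mathcal H$ by
\[ \alpha_v(g,i)=\varepsilon_i\,v(ga_iC)\quad\text{if }i\in\mathcal I,\qquad \alpha_v(g,i)=0\quad\text{otherwise.} \]
Then $\|\alpha_v\|^2=Nm\|v\|^2$. For $0\le q<1$, put
\[ W_0=\{\alpha_v\mid v\in\ell^2(\hat A/C)\},\qquad W_q=(1-qS)\inv W_0 . \]
A vector in $W_q$ records sums of $v$ along strands, over stretches of length about $1/(1-q)$.

Each $W_q$ is a closed $\hat A$--invariant subspace isomorphic to $\ell^2(\hat A/C)$, so it has dimension $1/m$. Let $P$ be the orthogonal projection onto $W_q$. By equivariance, the diagonal entry of $P$ at $(g,i)$ is a number $p_i\ge0$ that does not depend on $g$. We have
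\begin{equation}\label{eq:trace}
\sum_{i\in\BZ}p_i=\frac1m .
\end{equation}

A bounded function $\psi\co X\to\BR$ acts on $\mathcal H$ by multiplying the $(g,i)$ coordinate by $\psi(\iota_g(i))$.

\begin{lemma}\label{lm:CT}
Let $\psi\co X\to\BR$ be bounded. If $q=0$, or if $\psi$ is $(1-q)/5$--Lipschitz, then $\|e^\psi Pe^{-\psi}\|\le5$.
\end{lemma}

\begin{proof}
We have $e^{\pm\psi}\alpha_v=\alpha_{e^{\pm\psi}v}$, so $e^{\pm\psi}W_0=W_0$. If $q=0$, it follows that the self-adjoint operator $e^\psi$ commutes with $P$, and we are done.

Otherwise put $S_\pm=e^{\pm\psi}Se^{\mp\psi}$. Then $\|S_\pm-S\|\le e^{(1-q)/5}-1\le(1-q)/4$, and hence
\[ \|(1-qS_\pm)\inv\|\le\frac4{3(1-q)},\qquad e^{\pm\psi}W_q=(1-qS_\pm)\inv W_0 . \]
Given $y\in\mathcal H$, let $h=e^\psi Pe^{-\psi}y$. Then $h\in e^\psi W_q$, and $y-h$ is orthogonal to $e^{-\psi}W_q$. The vector $h'=(1-qS_-)\inv(1-qS_+)h$ belongs to $e^{-\psi}W_q$, and
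\[ \|h'-h\|=\|(1-qS_-)\inv q(S_--S_+)h\|\le\tfrac23\|h\|. \]
Therefore
\[ \tfrac13\|h\|^2\le|\la h,h'\ra|=|\la y,h'\ra|\le\tfrac53\|y\|\,\|h\|. \qedhere \]
\end{proof}

In the next two statements, the exponential term is to be omitted when $q=0$.

\begin{lemma}\label{lm:clusters}
Let $\CS\subset\hat A\times\BZ$ be a disjoint union of sets $B$ whose locations in $X$ are pairwise at distance at least $r>0$. Then
\[ \|\one_\CS P\one_\CS\|\le\sup_B\sum_{(g,i)\in B}p_i+24e^{-(1-q)r/5}. \]
\end{lemma}

\begin{proof}
We may assume that $\CS$ is finite. Put $\Delta=\sum_B\one_BP\one_B$. Each block of $\Delta$ is positive, so its norm is at most its ordinary trace. Thus $\|\Delta\|$ is bounded by the first term on the right, and also by $1$.

Suppose that $q>0$, and let $b=(1-q)r/10$. Choose independent uniform signs $\omega_B=\pm1$, and let $\psi$ equal $\omega_Bb$ on the locations of $B$. This function is $(1-q)/5$--Lipschitz, and it extends to a bounded function on $X$ with the same Lipschitz constant. The average of $\one_\CS e^\psi Pe^{-\psi}\one_\CS$ over the signs is
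\[ \Delta+\cosh^2(b)\,(\one_\CS P\one_\CS-\Delta). \]
By Lemma \ref{lm:CT} this has norm at most $5$. Hence
\[ \|\one_\CS P\one_\CS-\Delta\|\le 6/\cosh^2b\le24e^{-2b}. \]
If $q=0$, the same argument applies with $b$ arbitrarily large.
\end{proof}

\subsection{Almost orthogonality}

Put $\epsilon=4\sqrt{\tau/m}=4/\sqrt M$.

\begin{proposition}\label{prop:orth}
For every $h\in W_q$ and every integer $d\ge1$,
\[ |\la S^dh,h\ra|\le\bigl(\epsilon+14e^{-(1-q)d/80}\bigr)\|h\|^2 . \]
\end{proposition}

\begin{proof}
Fix a base point in $X$, and let the \emph{depth} of a point be its distance from the base point. Let $\iota_g(s_g)$ be the point of least depth on the strand $\iota_g$. Define
\[ \CS_+=\{(g,i)\mid i\ge s_g+d/2\},\qquad \CS_-=\{(g,i)\mid i\le s_g-d/2\}. \]
For every $(g,i)$, either $(g,i)\in\CS_+$ or $(g,i-d)\in\CS_-$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:split}
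|\la S^dh,h\ra|\le\bigl(\|\one_{\CS_+}h\|+\|\one_{\CS_-}h\|\bigr)\|h\|.
\end{equation}

\begin{claim*}
$\|\one_{\CS_\pm}P\one_{\CS_\pm}\|\le4\tau/m+48e^{-(1-q)d/40}$.
\end{claim*}

The two cases are symmetric, so consider $\CS_+$. Put $r=d/8$. If $(g,i)\in\CS_+$, then the geodesic from $\iota_g(i)$ to the base point follows the strand backwards for a distance of at least $4r$. Define the \emph{level} $j$ of $(g,i)$ by requiring the depth of $\iota_g(i)$ to lie in $[jr,(j+1)r)$. Define its \emph{anchor} to be the point of depth $(j-1)r$ on this geodesic. A \emph{cluster} is the set of all elements of $\CS_+$ with a given anchor.

Distinct clusters of the same level are at distance at least $2r$. Clusters whose levels differ by two or more are at distance at least $r$. So Lemma \ref{lm:clusters} applies to the union of the clusters of even level, and to the union of those of odd level.

Fix a cluster $B$ with anchor $z$, and fix $i$. If $(g,i)\in B$, then $z=\iota_g(i-u_g)$ for some $u_g\in[r,2r)$, and the strand continues from $z$ towards the base point for a further distance of at least $2r$. Thus, if $(g,i)$ and $(g',i)$ both lie in $B$, then
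\[ \iota_g(s)=\iota_{g'}(s+u_g-u_{g'})\qquad\text{for } i-u_g-2r\le s\le i-u_g . \]
For $g\ne g'$, Lemma \ref{lm:shift} gives $|u_g-u_{g'}|>2r/\tau$. So at most $1+\tau/2\le2\tau$ elements of $B$ have second coordinate $i$. By \eqref{eq:trace}, the sum of the diagonal entries of $P$ over $B$ is at most $2\tau/m$.

We have $\|\one_\CS P\one_\CS\|=\|P\one_\CS P\|$, and this is subadditive in $\CS$. Adding the bounds for even and odd levels proves the claim.

Since $h=Ph$, we have $\|\one_{\CS_\pm}h\|^2\le\|\one_{\CS_\pm}P\one_{\CS_\pm}\|\,\|h\|^2$. The proposition follows from \eqref{eq:split} and the claim.
\end{proof}

\subsection{Comparing scales}

Fix a nonzero real $v\in\ell^2(\hat A/C)$, and put $\gamma(d)=\la S^d\alpha_v,\alpha_v\ra$. This function is even, satisfies $|\gamma(d)|\le\gamma(0)$, and vanishes for $|d|\ge L$. Consider the polynomial
\[ U(x)=\sum_{d\in\BZ}x^{|d|}\gamma(d). \]
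Its values at the ends of $[0,1]$ are
\begin{equation}\label{eq:ends}
U(0)=Nm\|v\|^2,\qquad U(1)=\sum_{g\in\hat A}\Bigl(\sum_{i\in\mathcal I}\varepsilon_iv(ga_iC)\Bigr)^2 .
\end{equation}
Let $\nu$ be the spectral measure of $\alpha_v$ for $S$, and let $K_x(\theta)=(1-x^2)/|1-xe^{i\theta}|^2$ be the Poisson kernel. For $0\le x<1$ we have $U(x)=\int K_x\,d\nu>0$.

We want to show that $U(1)$ is not much smaller than $U(0)$. The next lemma bounds the rate of change of $U$ at one scale by its value at a finer scale.

\begin{lemma}\label{lm:delay}
There is a universal constant $C_0\ge1$ such that, if $\epsilon\le1/4$, then for all $0<t\le1$,
\[ t\,|U'(1-t)|\le2C_0\sqrt\epsilon\;U\bigl(1-\min\{1,t/\sqrt\epsilon\}\bigr). \]
\end{lemma}

\begin{proof}
Put $x=1-t$. First suppose that $t\ge\sqrt\epsilon$. Proposition \ref{prop:orth} with $q=0$ gives $|\gamma(d)|\le\epsilon\gamma(0)$ for $d\ne0$. Hence
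\[ t|U'(x)|\le2\epsilon\gamma(0)/t\le2\sqrt\epsilon\,U(0). \]

Now suppose that $t<\sqrt\epsilon$, so that $x\ge1/2$. Put $s=t/\sqrt\epsilon$, $q=1-s$ and $h=(1-qS)\inv\alpha_v$. The spectral measure of $h$ is $\nu_h=|1-qe^{i\theta}|^{-2}\nu$. In particular $U(q)=(1-q^2)\|h\|^2\ge s\|h\|^2$. For $0<y<1$ define
\[ H(y)=\int K_y\,d\nu_h=\sum_{d\in\BZ}y^{|d|}\la S^dh,h\ra . \]
We have the identity
\[ |1-qe^{i\theta}|^2=\frac qy\,|1-ye^{i\theta}|^2+b(y),\qquad\text{where } b(y)=(1-q)^2-\frac qy(1-y)^2 . \]
Multiplying by $K_y$ and integrating against $\nu_h$ gives
\begin{equation}\label{eq:U}
U(y)=q\Bigl(\frac1y-y\Bigr)\|h\|^2+b(y)H(y).
\end{equation}

We differentiate \eqref{eq:U} at $y=x$, keeping $q$ fixed. Since $q\le x$ and $x\ge1/2$, we have $0\le b(x)\le s^2$ and $0\le b'(x)\le8t$. The derivative of $q(1/y-y)$ at $x$ has absolute value at most $5$. Summing the bounds of Proposition \ref{prop:orth} gives a universal $C_1$ with
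\[ |H(x)|\le C_1\Bigl(\frac1s+\frac\epsilon t\Bigr)\|h\|^2,\qquad |H'(x)|\le C_1\Bigl(\frac1{s^2}+\frac\epsilon{t^2}\Bigr)\|h\|^2 . \]
As $t\le s$ and $\epsilon\le1$, it follows that $|U'(x)|\le C_0(1+\epsilon s^2/t^2)\|h\|^2$ for a universal $C_0\ge1$. Therefore
\[ t|U'(x)|\le C_0\Bigl(\frac ts+\frac{\epsilon s}t\Bigr)U(q)=2C_0\sqrt\epsilon\,U(1-s). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fox}]
Put $\eta=6C_0\sqrt\epsilon$. Choose $M$ so large that
\[ \epsilon\le1/4,\qquad \eta\le\delta/3,\qquad \epsilon^{-\eta/2}\le2 . \]
This choice depends only on $\delta$. Write $u(t)=U(1-t)$. We claim that
\begin{equation}\label{eq:slow}
t|u'(t)|<\eta\,u(t)\qquad\text{for all }0<t\le1 .
\end{equation}
This holds at $t=1$ by Lemma \ref{lm:delay}. If it fails somewhere, let $t_0$ be the largest point at which it fails. On $[t_0,1]$ the derivative of $\log u$ with respect to $\log t$ has absolute value at most $\eta$. So
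\[ u(\min\{1,t_0/\sqrt\epsilon\})\le\epsilon^{-\eta/2}u(t_0)\le2u(t_0). \]
Lemma \ref{lm:delay} now gives $t_0|u'(t_0)|\le4C_0\sqrt\epsilon\,u(t_0)<\eta\,u(t_0)$, a contradiction.

Integrating \eqref{eq:slow} gives $U(1-t)\ge t^{\delta/3}U(0)$. On the other hand,
\[ |U(1)-U(1-t)|\le t\sum_d|d|\,|\gamma(d)|\le tL^2\,U(0). \]
Taking $t=(2L)^{-3}$, we obtain
\begin{equation}\label{eq:final}
U(1)\ge\Bigl((2L)^{-\delta}-\frac1{8L}\Bigr)U(0)\ge\tfrac14L^{-\delta}\,U(0).
\end{equation}

Define an operator $D$ on $\ell^2(\hat A)$ by $(D\xi)(g)=\sum_{i\in\mathcal I}\varepsilon_i\xi(ga_i)$. It is the adjoint of right multiplication by $\partial_ew$. If $\xi$ is the pullback of $v$ to $\hat A$, then $\|\xi\|^2=m\|v\|^2$. So \eqref{eq:ends} and \eqref{eq:final} say that
\[ \|D\xi\|^2\ge\tfrac14NL^{-\delta}\|\xi\|^2 . \]
As $D$ has real coefficients, this inequality extends to all complex $\xi$ that are constant on the cosets $gC$. These form a closed invariant subspace of dimension $1/m$. The theorem follows, since $n_D=n_{\partial_ew}$.
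\end{proof}

\section{Finding volume}\label{sc:volume}

We can now locate a definite part of the Brown measure near the circle of radius $\sqrt{\lambda_\phi}$.

\begin{proposition}\label{prop:mass}
Let $f$ be a relative train-track map with an exponentially growing stratum $H_r$, and let $\tau$ be as in Proposition \ref{prop:tiles}. Then for every $\delta\in(0,1)$,
\[ \mu_f\bigl\{|z|\ge\lambda_r^{(1-\delta)/2}\bigr\}\ge\frac1{M(\delta)\,\tau}. \]
\end{proposition}

\begin{proof}
We use the notation of Section \ref{sc:twist}, and now give every edge of $T$ length one. Let $L_n$ be the number of edges of the tile $w_n$. Choose an edge $e'$ of $T$ whose orbit accounts for $N_n\ge L_n/|E|$ of them.

The operator $J_f^{pn}$ sends a lift of $e$ to the $1$--chain of a lift of $f^{pn}(e)$. So, up to multiplication on both sides by elements of $G_\phi$ and a sign, $\partial_{e'}w_n$ is an entry of the matrix $J_f^{pn}$. By Theorem \ref{th:fox},
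\[ n_{J_f^{pn}}(b_n)\ge\frac1{M(\delta)\tau},\qquad\text{where } b_n=\tfrac12\sqrt{L_n^{1-\delta}/|E|}. \]
Since $L_n$ is comparable to $\lambda_r^{pn}$, the numbers $b_n^{1/(pn)}$ converge to $\lambda_r^{(1-\delta)/2}$.

Let $\varrho$ be smaller than this limit. For large $n$, the spectral measure of $|J_f^{pn}|^{1/(pn)}$ gives mass at least $1/(M(\delta)\tau)$ to the closed set $[\varrho,\infty)$. By Theorem \ref{th:HS}, the same bound holds for $\mu_f\{|z|\ge\varrho\}$. Let $\varrho$ increase to the limit.
\end{proof}

The matching upper bound is elementary.

\begin{lemma}\label{lm:radius}
Let $\phi$ be exponentially growing. If $f$ is a relative train-track map for $\phi$, then $\mu_f$ is supported in the disk $|z|\le\sqrt{\lambda_\phi}$. The same holds for some representative of $\phi$ on the rose with $k$ petals.
\end{lemma}

\begin{proof}
In a tree, a path and its tightening define the same $1$--chain. So for any representative $f$, the trace $\Tr|J_f^n|^2$ is the total number of edges in the paths $[f^n(e)]$, $e\in E$.

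For a relative train-track map, the transition matrix is block triangular with spectral radius $\lambda_\phi$. Hence this number is at most a polynomial in $n$ times $\lambda_\phi^n$. For $\varrho>\sqrt{\lambda_\phi}$ we get
\[ n_{J_f^n}(\varrho^n)\le\varrho^{-2n}\Tr|J_f^n|^2\longrightarrow0 . \]
Theorem \ref{th:HS} gives $\mu_f\{|z|>\varrho\}=0$.

Now choose a base vertex of $\Gamma$ and a path $\sigma$ from it to its image under $f$. These determine an automorphism $\Phi$ representing $\phi$. For a based loop $x$, the element $\Phi^n(x)$ is represented by $\sigma_nf^n(x)\overline{\sigma}_n$, where $\sigma_n=\sigma f(\sigma)\cdots f^{n-1}(\sigma)$. Its length is again at most a polynomial times $\lambda_\phi^n$. So the same argument applies to the map of the rose given by $\Phi$.
\end{proof}

Our two main results follow by inserting these bounds in \eqref{eq:jensen}.

\begin{theorem}\label{th:volume}
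There is a universal constant $c>0$ such that, for every $k\ge 2$ and every fully irreducible $\phi\in\Out F_k$,
\[ \frac{c}{\tw(\phi)}\log\lambda_\phi\;\le\;\Vol(\phi)\;\le\;\frac{k}{2}\log\lambda_\phi . \]
\end{theorem}

\begin{proof}
Let $f$ be a train-track map for $\phi$. By Proposition \ref{prop:tiles} we may take $\tau\le2\tw(\phi)$. Apply Proposition \ref{prop:mass} with $\delta=1/2$. Together with \eqref{eq:voldet} and \eqref{eq:jensen}, it gives
\[ \Vol(\phi)=\int\log^+|z|\,d\mu_f\ge\frac1{2M(1/2)\tw(\phi)}\cdot\frac14\log\lambda_\phi . \]
So we can take $c=1/(8M(1/2))$. For the upper bound, use the representative on the rose from Lemma \ref{lm:radius}. Its Brown measure has mass $k$ and is supported in $|z|\le\sqrt{\lambda_\phi}$.
\end{proof}

\begin{theorem}\label{th:expansion}
Let $f$ be a relative train-track map for an exponentially growing $\phi\in\Out F_k$. Then $V_f(s)=0$ for $0<s\le\lambda_\phi^{-1/2}$, and $V_f(s)>0$ for $s>\lambda_\phi^{-1/2}$.
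\end{theorem}

\begin{proof}
The first statement follows from Lemma \ref{lm:radius} and \eqref{eq:jensen}. For the second, choose a stratum with $\lambda_r=\lambda_\phi$, and choose $\delta$ so small that $s\lambda_\phi^{(1-\delta)/2}>1$. By Proposition \ref{prop:mass}, the integrand in \eqref{eq:jensen} is positive on a set of positive measure.
\end{proof}

We record two more consequences of Theorem \ref{th:volume}. Handel and Mosher bounded the ratio of $\log\lambda_\phi$ to $\log\lambda_{\phi\inv}$ by a constant depending only on $k$ \cite{HM}, and Clay suggested approaching this ratio through the volume \cite{Clay}. When the twisting is bounded, we get a bound that is linear in $k$.

\begin{corollary}\label{co:more}\leavevmode
\begin{enumerate}
\item If $\phi\in\Out F_k$ is fully irreducible, then
\[ \log\lambda_\phi\le\frac{k\tw(\phi)}{2c}\,\log\lambda_{\phi\inv}. \]
\item Let $\phi_n\in\Out F_k$ be pairwise non-conjugate fully irreducible elements of bounded volume. Then $\tw(\phi_n)\to\infty$. Moreover, for each $\epsilon>0$ and all large $n$, every axis of $\phi_n$ enters $CV_k^\epsilon$.
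\end{enumerate}
\end{corollary}

\begin{proof}
The groups $G_\phi$ and $G_{\phi\inv}$ are isomorphic, so $\Vol(\phi)=\Vol(\phi\inv)$. This and Theorem \ref{th:volume} give (1).

Each fully irreducible element has a train-track map on a graph with at most $3k-3$ edges, and the entries of its transition matrix are bounded in terms of $k$ and the expansion factor \cite{BH}. So only finitely many conjugacy classes have expansion factor below a given bound. In (2) we therefore have $\lambda_{\phi_n}\to\infty$. Now apply Theorem \ref{th:volume} and Proposition \ref{prop:thick}.
\end{proof}

\section{Example}\label{sc:example}

We finish with a family to which Corollary \ref{co:more}(2) applies. It shows that the twisting cannot be removed from Theorem \ref{th:volume}.

A splitting of $F_k$ over an infinite cyclic group $\la c\ra$ determines a \emph{Dehn twist}. For an amalgam, the twist fixes one factor and conjugates the other by $c$. For an HNN-extension, it fixes the vertex group and multiplies the stable letter by $c$.

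Let $k\ge3$, and let $\delta_1$, $\delta_2$ be the Dehn twists of two splittings that satisfy the hypotheses of \cite[Theorem 6.6]{CP}. That is, the splittings fill, and generators of their edge groups are neither separable nor simultaneously elliptic in any tree of $\overline{CV}_k$. Let $\phi_n$ be the outer class of $\delta_1^n\delta_2^{-n}$. Clay and Pettet showed that, for large $n$, the element $\phi_n$ is fully irreducible and $\log\lambda_{\phi_n}$ is comparable to $\log n$.

\begin{theorem}\label{th:example}
The volumes $\Vol(\phi_n)$ are bounded. Consequently $\Vol(\phi_n)/\log\lambda_{\phi_n}\to0$.
\end{theorem}

\begin{proof}
For an equivariant operator $Y$, put
\[ \mathsf h(Y)=\Tr\log(1+|Y|)=\int_0^\infty\frac{n_Y(b)}{1+b}\,db . \]
Then $\log\det Y\le\mathsf h(Y)$. The singular value inequalities of \cite[Lemma 2.5]{FK} show that, for almost every $b$, both $n_{Y+Z}(2b)$ and $n_{YZ}(b^2)$ are at most $n_Y(b)+n_Z(b)$. Integrating gives
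\begin{equation}\label{eq:h}
\mathsf h(Y+Z),\ \mathsf h(YZ)\le3\bigl(\mathsf h(Y)+\mathsf h(Z)\bigr).
\end{equation}

Let $1\ne u\in F_k$, and put $\Sigma_n(u)=1+u+\dots+u^{n-1}$. The spectral measure of $u$ is uniform on the circle, so
\[ \mathsf h(\Sigma_n(u))\le\frac1{2\pi}\int_0^{2\pi}\log\Bigl(1+\frac2{|1-e^{i\theta}|}\Bigr)d\theta . \]
The right side is finite and does not depend on $n$ or $u$.

For a fixed $x\in F_k$, the element $\delta_i^{\pm n}(x)$ is a product of fixed elements and $n$-th powers of fixed elements, with a number of factors that is independent of $n$. Hence $\delta_1^n\delta_2^{-n}(x)$ is built from the generators by a bounded number of products, inversions and $n$-th powers. Fox derivatives satisfy
\[ \partial(uv)=\partial u+u\,\partial v,\qquad\partial(u\inv)=-u\inv\partial u,\qquad\partial(u^n)=\Sigma_n(u)\,\partial u . \]
Let $f_n$ be the map of the rose given by $\delta_1^n\delta_2^{-n}$. By these rules, each entry of $I-J_{f_n}$ is obtained from signed group elements and elements $\Sigma_n(u)$, $u\ne1$, by a bounded number of sums and products. By \eqref{eq:h}, the numbers $\mathsf h(I-J_{f_n})$ are bounded. By \eqref{eq:voldet}, so are the volumes.
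\end{proof}

\begin{thebibliography}{99}

\bibitem{BFH} M.~Bestvina, M.~Feighn, and M.~Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. 7 (1997), 215--244.

\bibitem{BH} M.~Bestvina and M.~Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. (2) 135 (1992), 1--51.

\bibitem{Brock} J.~Brock, \emph{Weil--Petersson translation distance and volumes of mapping tori}, Comm. Anal. Geom. 11 (2003), 987--999.

\bibitem{Brown} L.~G. Brown, \emph{Lidskii's theorem in the type II case}, in Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986, 1--35.

\bibitem{Clay} M.~Clay, \emph{$\ell^2$--torsion of free-by-cyclic groups}, Q. J. Math. 68 (2017); arXiv:1509.09258.

\bibitem{Clay2} M.~Clay, \emph{Chain flaring and $L^2$--torsion of free-by-cyclic groups}, Groups Geom. Dyn.

\bibitem{CP} M.~Clay and A.~Pettet, \emph{Relative twisting in Outer space}, J. Topol. Anal. 4 (2012), 173--201.

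\bibitem{CT} J.~M. Combes and L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973), 251--270.

\bibitem{DFL} J.~Dubois, S.~Friedl, and W.~L\"uck, \emph{The $L^2$--Alexander torsion of 3--manifolds}, J. Topol. 9 (2016), 889--926.

\bibitem{FK} T.~Fack and H.~Kosaki, \emph{Generalized $s$--numbers of $\tau$--measurable operators}, Pacific J. Math. 123 (1986), 269--300.

\bibitem{Haagerup} U.~Haagerup, \emph{An example of a non nuclear $C^*$--algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

\bibitem{HS} U.~Haagerup and H.~Schultz, \emph{Invariant subspaces for operators in a general $\mathrm{II}_1$--factor}, Publ. Math. Inst. Hautes \'Etudes Sci. 109 (2009), 19--111.

\bibitem{HM} M.~Handel and L.~Mosher, \emph{The expansion factors of an outer automorphism and its inverse}, Trans. Amer. Math. Soc. 359 (2007), 3185--3208.

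\bibitem{KKT} E.~Kin, S.~Kojima, and M.~Takasawa, \emph{Entropy versus volume for pseudo-Anosovs}, Experiment. Math. 18 (2009), 397--407.

\bibitem{KM} S.~Kojima and G.~McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. 22 (2018), 2403--2426.

\bibitem{Luck} W.~L\"uck, \emph{$L^2$--invariants: theory and applications to geometry and $K$--theory}, Springer, 2002.

\bibitem{LS} W.~L\"uck and T.~Schick, \emph{$L^2$--torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999), 518--567.

\bibitem{Powers} R.~T. Powers, \emph{Simplicity of the $C^*$--algebra associated with the free group on two generators}, Duke Math. J. 42 (1975), 151--156.

\bibitem{RA} J.~A. Robinson Arrieta, \emph{Chain flaring fails on the rose for atoroidal irreducible automorphisms}, arXiv:2610.34571.

\end{thebibliography}

\end{document}
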